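\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{remark*}{Remark}
\newtheorem*{example*}{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Cont}{\mathrm{Cont}_0}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Orderability of prequantization bundles]{Orderability of prequantization bundles via the Seidel representation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Sigma$ be the circle bundle of a negative line bundle $M=\mathrm{Tot}(L\to B)$ over a closed symplectic manifold. We prove that $\Sigma$ is orderable unless, for every tame almost complex structure, every point of $B$ lies on a tree of holomorphic spheres with $c_1(TM)>0$. No monotonicity is assumed. Under the same hypothesis, every contactomorphism isotopic to the identity has a translated point for every contact form.

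For example, $\Sigma$ is orderable if $B$ is not uniruled, if $L$ is sufficiently negative, or if $B$ is projective and $K_B\otimes L^{-1}$ is nef. Among polarized surfaces, only $(\P^2,\cO(1))$ and scrolls can give non-orderable circle bundles.

The symplectic cohomology of $M$ often vanishes in these cases. We replace the fibre $\C$ of $L$ by the blow-up of $\C^2$ and find a superheavy set by computing Seidel elements.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Contact rigidity versus symplectic cohomology}
Let $(B,\omega_B)$ be a closed connected symplectic manifold, and let
$$\boxed{M=\mathrm{Tot}(L\to B),\qquad c_1(L)=-[\omega_B]}$$
be a negative line bundle. Its unit circle bundle $\pi:\Sigma\to B$ has a connection form $\theta$ with $d\theta=\pi^*\omega_B$. The contact manifold $(\Sigma,\ker\theta)$ is the \emph{prequantization} of $B$. Write $\Cont(\Sigma)$ for the identity component of its contactomorphism group.

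A loop in $\Cont(\Sigma)$ is \emph{positive} if its contact Hamiltonian is everywhere positive. The manifold $\Sigma$ is \emph{orderable} if no positive loop is contractible. Eliashberg and Polterovich \cite{EP} introduced this property and showed that it is equivalent to the natural partial order on the universal cover of $\Cont(\Sigma)$ being non-trivial. Prequantizations were among their first examples. Not all of them are orderable: Eliashberg, Kim and Polterovich \cite{EKP} found contractible positive loops on $S^{2m+1}$ for $m\geq1$, which is the case $\cO(-1)\to\P^m$. Our subject is the question of which prequantizations are orderable.

A closely related question is due to Sandon \cite{Sandon}. A point $w$ is a \emph{translated point} of $\varphi\in\Cont(\Sigma)$ for a contact form $\alpha$ if $(\varphi^*\alpha)_w=\alpha_w$ and $\varphi(w)$ lies on the Reeb orbit of $\alpha$ through $w$. When do translated points exist? Again the sphere is an exception \cite{Cant}.

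One usually answers such questions using the symplectic cohomology of a filling. Ritter \cite{Ritter} computed it for the filling $M$, under a weak monotonicity assumption: $SH^*(M)$ is the quotient of $QH^*(M)$ by the generalized kernel of $c_1(L)$. It vanishes if $c_1(TM)=0$ or if $L$ is very negative, while it is non-zero for $\cO(-1)\to\P^m$. So $SH^*(M)$ does not directly detect the rigidity of $\Sigma$. We show that the Seidel representation, which is the tool behind Ritter's computation, does detect it when applied to a different space.

Our hypothesis concerns the class $c_1(TM)=c_1(TB)-[\omega_B]$.

\medskip
\noindent\textbf{Condition $(\star)$.} \emph{There are an $\omega_B$-tame almost complex structure $J_B$ and a point $b\in B$ such that the class $\beta$ of every genus zero stable $J_B$-holomorphic map through $b$ satisfies}
$$\boxed{c_1(TB)(\beta)\leq\omega_B(\beta).}$$

\begin{theorem}\label{main}
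Assume $(\star)$. Then:
\begin{enumerate}
\item $\Sigma$ is orderable.
\item Every $\varphi\in\Cont(\Sigma)$ has a translated point, for every contact form defining $\ker\theta$.
\item If $\Phi:B\to\R^n$ has Poisson commuting components, then some fibre of $\Phi\circ\pi$ cannot be displaced by any element of $\Cont(\Sigma)$.
\end{enumerate}
\end{theorem}

The inequality in $(\star)$ cannot be relaxed by $1$. For $\cO(-1)\to\P^1$ the zero section has $c_1(TM)=1$, and $S^3$ is not orderable.

\subsection{The non-uniruled case}
\begin{corollary}\label{uniruled}
If $\Sigma$ is not orderable, then for every $\omega_B$-tame $J_B$ every point of $B$ lies on a non-constant $J_B$-holomorphic sphere.
\end{corollary}
\begin{proof}
If $b$ lies on no such sphere, then $(\star)$ holds vacuously.
\end{proof}

\subsection{The case $c_1(TB)=\lambda[\omega_B]$}
\begin{corollary}
If $c_1(TB)=\lambda[\omega_B]$ on $\pi_2(B)$ for some $\lambda\leq1$, then all conclusions of Theorem \ref{main} hold.
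\end{corollary}
\begin{proof}
Condition $(\star)$ holds for any $J_B$ and $b$.
\end{proof}

\begin{example*}
This covers every prequantization of a Calabi--Yau or negatively monotone manifold, and the circle bundle of the canonical bundle of every Fano manifold.
\end{example*}

\subsection{Very negative line bundles}
The next result is a contact counterpart of the Kodaira-type vanishing theorem in \cite{Ritter}.

\begin{corollary}
Let $L\to B$ be negative, let $L'\to B$ be any complex line bundle, and let $\eta$ be a closed form representing $-c_1(L')$. For $k\gg0$, all conclusions of Theorem \ref{main} hold for the circle bundle of $L'\otimes L^{k}$ over $(B,\,k\omega_B+\eta)$.
\end{corollary}
\begin{proof}
Fix an $\omega_B$-tame $J_B$ and a closed form $\varrho$ representing $c_1(TB)$. For $k\gg0$, both $k\omega_B+\eta$ and $k\omega_B+\eta-\varrho$ tame $J_B$. So $(\star)$ holds.
\end{proof}

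Note that $c_1(L'\otimes L^k)$ may be primitive, and $\Sigma$ may be simply connected.

\subsection{Projective manifolds}
\begin{corollary}\label{projective}
Let $B$ be a complex projective manifold of dimension $m$, and let $A=L^{-1}$ be ample. All conclusions of Theorem \ref{main} hold in each of these cases:
\begin{enumerate}
\item $B$ is not uniruled;
\item $K_B+A$ is nef, for instance if $A\cdot C\geq m+1$ for all rational curves $C$.
\end{enumerate}
If $m=2$ and $\Sigma$ is not orderable, then $(B,A)=(\P^2,\cO(1))$, or $B$ is a $\P^1$-bundle over a curve and $A$ has degree $1$ on the fibres.
\end{corollary}
\begin{proof}
Use the integrable $J_B$. In case (1) a very general point lies on no rational curve. In case (2), $(\star)$ holds at every point; the numerical criterion follows from the cone theorem \cite{KM}. If $m=2$ and $K_B+A$ is not nef, then there is an extremal rational curve with $-K_B\cdot C>A\cdot C\geq1$. By the classification of extremal rays on surfaces \cite{KM}, either $B$ is a $\P^1$-bundle with $A\cdot C=1$ on the fibres, or $B=\P^2$ and $A$ is $\cO(1)$ or $\cO(2)$. The last case gives $\R\P^5$, which is orderable \cite{Givental,EP}.
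\end{proof}

\subsection{How the blow-up of $\C^2$ enters}
Let $S\Sigma=((0,\infty)\times\Sigma,\,d(R\theta))$ be the symplectization. A contact isotopy lifts to $S\Sigma$, where it can distort $R$ by an arbitrarily large factor. So we look for closed manifolds which contain a rigid level of $S\Sigma$ with arbitrarily much room on both sides.

\begin{theorem}\label{heavy}
For each integer $N\geq4$ there is a closed symplectic manifold $P$ containing
$$W=\{\tfrac2N<R<N-1\}\times\{|x-1|<\tfrac1N\}\subset S\Sigma\times T^*S^1$$
as an open subset, where $x$ is the fibre coordinate of $T^*S^1$. If $(\star)$ holds, then
$$\boxed{Z=\{R=1+\tfrac1N,\ x=1\}\cong\Sigma\times S^1}$$
is superheavy in $P$ for a non-zero idempotent of $QH^*(P)$.
\end{theorem}

The manifold $P$ is a fibrewise compactification of
$$\mathrm{Tot}(L\boxtimes\cO(-1)\to B\times\P^1),$$
with $B$ made very small. This is the total space of the fibration over $\P^1$ which computes the Seidel element of $M$ in \cite{Ritter}. We view it instead as a bundle over $B$, whose fibre is the blow-up of $\C^2$. That fibre has non-zero symplectic cohomology \cite{Ritter} and contains a Floer theoretically essential torus \cite{Smith}. The set $Z$ is the union of these tori.

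Here is a heuristic reason for the construction. In $M$, a circle fibre of $\Sigma$ bounds one holomorphic disc, and this disc kills Floer cohomology. In $P$ it bounds two discs of the same area, and these can cancel.

The proof has three steps. First, $P$ carries a Hamiltonian $T^2$-action, and $(\star)$ implies that spheres in $B$ contribute only higher order terms to certain coefficients of its Seidel elements. Second, the leading terms force the Seidel elements to have a joint eigenvalue whose valuation is the moment map value of $Z$. Third, a Mayer--Vietoris argument turns this eigenvalue into superheaviness.

\subsection{Comparison with earlier work}
Orderability of prequantizations was known in several families.
\begin{itemize}
\item Real projective spaces, by Givental's non-linear Maslov index \cite{Givental,EP}. This was extended to lens spaces \cite{GKPS} and to certain monotone toric bases \cite{BZ}.
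\item Bases containing a suitable aspherical Lagrangian \cite{EP}, and symplectically aspherical bases \cite{AFM}.
\item Those with a Liouville filling whose symplectic cohomology is non-zero \cite{AM,CCD}, and certain finite quotients \cite{CKZ}.
\item Those whose Euler class is not invertible in $QH^*(B)$, when $B$ is aspherical or $c_1(TB)$ is proportional to $[\omega_B]$ with a restriction on the minimal Chern number. This is due to Albers--Kang \cite{AK2} and Bae--Kang--Kim \cite{BKK}, and is the closest earlier work.
\end{itemize}
The last results use versions of Rabinowitz Floer homology which exclude curves crossing the zero section, and the numerical assumptions ensure that these are defined. The ordinary version vanishes in many cases \cite{AK1}. We use only Floer theory on closed manifolds, which is available without such assumptions. We know of no earlier result that covers all non-uniruled bases, or all sufficiently positive polarizations of an arbitrary base. Statements like Theorem \ref{main}(3) appear in \cite{BZ} for toric bases and in \cite{SUV} in the presence of a Liouville filling.

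Several ingredients are borrowed. Superheavy sets and special fibres of moment maps are due to Entov--Polterovich \cite{EnP}. Passing rigidity to a symplectic quotient follows \cite{AbM,Borman}. Lemma \ref{max} is an instance of Varolgunes' Mayer--Vietoris argument \cite{Varolgunes}; for related inequalities see \cite{HLS,MSV}. The argument for leafwise intersections in \ref{leafwise} is of a standard type, compare \cite{Ginzburg}.

\subsection{What is left open}
Condition $(\star)$ is sufficient but not necessary: it fails for $\R\P^{2m+1}$ when $m\geq2$. We do not classify the orderable prequantizations for which it fails. Also, $(\star)$ is a statement about actual curves for one $J_B$. We expect that the vanishing of the corresponding Gromov--Witten invariants suffices, but we do not prove this.

\subsection{Outline of the paper, Conventions}
Section \ref{floer} reviews spectral invariants and Seidel elements. Section \ref{construction} constructs $P$, and Section \ref{calculation} calculates its Seidel elements to leading order. Section \ref{special} proves Theorem \ref{heavy}, and Section \ref{contact} proves Theorem \ref{main}.

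We put $S^1=\R/\Z$, and normalize $\theta$ so that its Reeb flow has period $1$. Hamiltonian vector fields satisfy $\omega(\cdot,X_H)=dH$, and $\phi_H^t$ is the flow. The Hamiltonian $H\#H'=H_t+H'_t\circ(\phi_H^t)^{-1}$ generates $\phi_H^t\phi_{H'}^t$. Time is reparametrized when a Hamiltonian needs to be periodic.

\section{Spectral invariants and Seidel elements}\label{floer}

In this section $(P,\Omega)$ is any closed connected symplectic manifold. We use Hamiltonian Floer theory and genus zero Gromov--Witten invariants in characteristic zero, as constructed by virtual techniques in \cite{FO,FOOO}. Sections \ref{complexes}--\ref{quasi} list the facts we need.

\subsection{Floer complexes}\label{complexes}
Let $\Lambda$ be the field of series $\sum a_jT^{\lambda_j}$ with $a_j\in\C$, $\lambda_j\in\R$, $\lambda_j\to\infty$. The valuation $\val$ is the least exponent. Let $\Lambda_0$ and $\Lambda_+$ be the subsets where $\val\geq0$ and $\val>0$. In $QH^*(P)=H^*(P;\Lambda)$ a sphere of area $\lambda$ has weight $T^\lambda$, and $\val(a)$ is the least exponent occurring in $a$.

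For non-degenerate $H$, let $CF(H)$ be the free $\Lambda_0$-module on the contractible $1$-periodic orbits. The differential counts Floer trajectories with weight $T^{\mathrm{energy}}$. The homology of $CF(H)\otimes\Lambda$ is canonically $QH^*(P)$.

For $H\geq H'$, a homotopy with $\partial_sH_s\leq0$ gives a continuation map $CF(H)\to CF(H')$ inducing the identity on $QH^*(P)$. It counts solutions $v$ with weight $T^{\mathcal E(v)}$, where
$$\mathcal E(v)=\int\big(|\partial_sv|^2-\partial_sH_s(v)\big)\,ds\,dt\geq0 .$$
Two composites of such maps with the same ends are chain homotopic over $\Lambda_0$. The chain homotopy counts solutions for a family of monotone homotopies, with the same weights. An $s$-independent solution is regular, and counts as $1$ in a continuation map, if the Hamiltonian is independent of $s$ near it.

\subsection{Spectral invariants}
For $0\neq a\in QH^*(P)$ define
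$$c(a,H)=\inf\{\lambda\in\R: T^\lambda a\textrm{ is represented by a cycle in }CF(H)\}.$$
This extends continuously to all $H$, and has the following properties \cite{Oh,FOOO}. Our signs are those of \cite{EnP}, so the action of a capped orbit is $\int H-\int_{\mathrm{cap}}\Omega$.
\begin{enumerate}
\item[(S1)] $c(a,0)=-\val(a)$.
\item[(S2)] $c(a,H)-c(a,H')\leq\int_0^1\max(H_t-H'_t)\,dt$.
\item[(S3)] $c(a*a',H\#H')\leq c(a,H)+c(a',H')$.
\item[(S4)] $c(a,H)$ and the action spectrum $\Spec(H)$ depend only on the homotopy class of the path $\phi_H^t$ with fixed ends and on the mean value of $H$ over $[0,1]\times P$.
\item[(S5)] If the periods of $\Omega$ and the exponents of $a$ lie in $\frac1m\Z$, then $c(a,H)$ lies in $\Spec(H)+\frac1m\Z$, which is a closed set of measure zero.
\end{enumerate}

\subsection{Seidel elements}\label{seidel}
Suppose $T^2$ acts on $P$ with moment map $\mu:P\to\R^2$. For $\nu\in\Z^2$, the function $\langle\nu,\mu\rangle$ generates a circle action. Let $P_\nu\to\P^1$ be the associated fibration with fibre $P$. Let $c_1^v$ be the first Chern class of its vertical tangent bundle, and let $u\in H^2(P_\nu;\R)$ be the class induced by $(\Omega,\langle\nu,\mu\rangle)$.

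Signs are fixed as follows. Near a fixed point $q$ write $\langle\nu,\mu\rangle=\langle\nu,\mu(q)\rangle+\pi\sum w_j|z_j|^2$. Then the constant section through $q$ has normal bundle $\bigoplus\cO(-w_j)$, and $u$ takes the value $\langle\nu,\mu(q)\rangle$ on it.

The Seidel element \cite{Seidel,McDuff,MT} is the sum over section classes
$$S_\nu=\sum_\sigma a_\sigma T^{u(\sigma)},\qquad a_\sigma\in H^{-2c_1^v(\sigma)}(P;\Q).$$
Here $\langle a_\sigma,Y\rangle$ is the Gromov--Witten count of holomorphic sections in class $\sigma$ which meet a cycle $Y$ in a fixed fibre. One has $S_0=1$ and $S_{\nu+\nu'}=S_\nu*S_{\nu'}$. For autonomous $T^2$-invariant $H$, the action of loops on Floer complexes \cite{Seidel,FOOO} gives
\begin{equation}\label{shift}
c(a,H-\langle\nu,\mu\rangle)=c(S_\nu*a,H).
\end{equation}

The count $\langle a_\sigma,Y\rangle$ does not depend on the tame almost complex structure, and is invariant under deformation of the symplectic form. It vanishes if no stable map in class $\sigma$ meets $Y$. It is the ordinary signed count if all such stable maps are regular sections meeting $Y$ transversely.

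\subsection{Partial quasi-states}\label{quasi}
Let $e\neq0$ be an idempotent of $QH^{\mathrm{even}}(P)$. For autonomous $H$, the sequence $c(e,jH)$ is subadditive by (S3). Following \cite{EnP}, put
$$\boxed{\zeta(H)=\lim_{j\to\infty}c(e,jH)/j\ \leq\ c(e,H).}$$
By (S2), $\zeta$ extends to continuous functions. It is monotone, it satisfies $\zeta(\lambda H+\lambda')=\lambda\zeta(H)+\lambda'$ for constants $\lambda\geq0$ and $\lambda'$, and
\begin{equation}\label{subadd}
\zeta(H+H')\leq\zeta(H)+\zeta(H')\quad\textrm{if }\{H,H'\}=0 .
\end{equation}
A compact set $Z$ is \emph{superheavy} for $e$ if $\min_ZH\leq\zeta(H)\leq\max_ZH$ for all continuous $H$. The upper bound implies the lower bound, since $\zeta(H)+\zeta(-H)\geq0$ by \eqref{subadd}.

\subsection{A max inequality}
\begin{lemma}\label{max}
Let $K$ generate a Hamiltonian circle action, and let $\kappa$ be a regular value of $K$. Let $F_\pm\geq0$ be continuous functions of $K$, with $F_\pm=0$ on $\{\pm(K-\kappa)\leq0\}$. Then
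$$\zeta(F_++F_-)\leq\max\{\zeta(F_+),\zeta(F_-)\}.$$
\end{lemma}
\begin{proof}
By continuity of $\zeta$ we may assume that $F_\pm$ is smooth and supported in $U_\pm=\{\pm(K-\kappa)>\delta\}$, where $\delta>0$ is so small that the band $\{|K-\kappa|\leq\delta\}$ contains no critical point. It suffices to prove
\begin{equation}\label{maxc}
c(e,F_++F_-)\leq\max\{c(e,F_+),c(e,F_-)\}+C
\end{equation}
with $C$ independent of $F_\pm$, and then apply this to $jF_\pm$.

\emph{Step 1: four Hamiltonians.} The stabilizers in the band have order at most some $n$. So a function of $K$ with slope in $(0,1/n)$ has no $1$-periodic orbits there. Fix $\eta\in(0,1/n)$. Fix functions $\rho_\pm\geq0$ of $K$ which are positive exactly where $\pm(K-\kappa)>\delta/2$, and so small that $\eta K+\rho_\pm$ has slope in $(0,1/n)$ on the band. Put
$$G_0^\pm=v_0^\pm,\qquad G_1^\pm=F_\pm+\rho_\pm+v_1^\pm,\qquad H_{ij}=\eta K+G_i^++G_j^-\quad(i,j\in\{0,1\}).$$
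Here $v_i^\pm$ is a time-dependent perturbation supported in $U_\pm$, with $|v_i^\pm|<\frac12\inf_{U_\pm}\rho_\pm$, which makes the orbits of $\eta K+G_i^\pm$ in $U_\pm$ non-degenerate. We choose $v_0^\pm$ independently of $F_\pm$.

Then $G_1^\pm\geq G_0^\pm$, with strict inequality on $U_\pm$. The flow of $H_{ij}$ preserves $U_+$, $U_-$ and the band, and has no $1$-periodic orbits in the band. Let $V_i^\pm$ be the $\C$-span of the contractible orbits of $\eta K+G_i^\pm$ in $U_\pm$. Then $CF(H_{ij})=(V_i^+\oplus V_j^-)\otimes\Lambda_0$ as a module.

\emph{Step 2: an exact sequence.} Interpolating linearly between $G_1^\pm$ and $G_0^\pm$ gives a homotopy commutative square of continuation maps. Let $\mathcal C$ be its total complex,
$$CF(H_{11})\longrightarrow CF(H_{10})\oplus CF(H_{01})\longrightarrow CF(H_{00}),$$
including the chain homotopy. Modulo $\Lambda_+$ only solutions with $\mathcal E=0$ contribute. These are $s$-independent orbits along which $\partial_sH_s=0$. For a map which changes $G^\pm$, they are exactly the orbits in $U_\mp$. For the chain homotopy there are none, because both $G^+$ and $G^-$ change. The Floer differentials also vanish modulo $\Lambda_+$. So $\mathcal C$ reduces to the exact sequence
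$$V_1^+\oplus V_1^-\longrightarrow(V_1^+\oplus V_0^-)\oplus(V_0^+\oplus V_1^-)\longrightarrow V_0^+\oplus V_0^- .$$
Lift a contracting homotopy of this sequence to $\mathcal C$. Its commutator with the differential is a null-homotopic chain map congruent to the identity modulo $\Lambda_+$. It is invertible, because $\mathcal C$ is free of finite rank. So $\mathcal C$ is acyclic, and on homology we get an exact sequence
$$HF(H_{11})\longrightarrow HF(H_{10})\oplus HF(H_{01})\longrightarrow HF(H_{00}),$$
whose second map is the difference of the continuation maps.

\emph{Step 3: the inequality.} The torsion of the finitely presented $\Lambda_0$-module $HF(H_{00})$ is killed by some $T^{C'}$, and $C'$ does not depend on $F_\pm$. Let $\lambda$ exceed both $c(e,H_{10})$ and $c(e,H_{01})$. Then $T^\lambda e$ is represented in both middle groups, and the difference of the images in $HF(H_{00})$ is torsion. By exactness, $T^{\lambda+C'}e$ is represented in $HF(H_{11})$. So $c(e,H_{11})\leq\lambda+C'$. Finally, $H_{ij}-iF_+-jF_-$ is bounded independently of $F_\pm$, so (S2) gives \eqref{maxc}.
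\end{proof}

\section{Construction of the manifold $P$}\label{construction}

\subsection{The fibre}
Fix an integer $N\geq4$ and put $\boxed{\eps=1/N}$. Let $F$ be the toric surface with moment map $(x,y)$ and moment polygon
$$\Delta=\{x\geq0,\ y\geq0,\ 1\leq x+y\leq N\}.$$
This is the blow-up of $\P^2=\C^2\cup\P^1$ at the origin. The functions $x$ and $y$ generate the rotations of the two coordinates of $\C^2$. The exceptional curve $E=\{x+y=1\}$ has area $1$, and the line at infinity $\{x+y=N\}$ has area $N$.

\subsection{The total space}
The function $R-x-y$ generates a free circle action on $S\Sigma\times F$. Define $(P,\Omega)$ as the symplectic quotient
$$\boxed{P=\{R=x+y-1+\eps\}/S^1=\Sigma\times_{S^1}F.}$$
This is a closed manifold, since $R$ ranges over $[\eps,N-1+\eps]$. It is a bundle over $B$ with fibre $F$, namely the fibrewise blow-up of $\P(L\oplus L\oplus\cO)$ along the zero section of $L\oplus L$. The torus action on $F$ induces one on $P$, with moment map $\mu=(x,y):P\to\Delta$.

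Over the interior of $\Delta$, the form on $F$ is $dx\wedge d\vartheta_1+dy\wedge d\vartheta_2$. Taking the slice $\vartheta_2=0$ and eliminating $y=R+1-\eps-x$ identifies $\mu^{-1}(\mathrm{int}\,\Delta)$ with an open subset of
$$(S\Sigma\times T^*S^1,\ d(R\theta)+dx\wedge d\vartheta_1).$$
If $2\eps<R<N-1$ and $|x-1|<\eps$, then $x>0$, $y>0$ and $1<x+y<N$. So this open subset contains the set $W$ of Theorem \ref{heavy}. Moreover
$$Z=\mu^{-1}(1,1).$$

\subsection{The fibrations $P_\nu$}
Let $\nu=(k,l)$ with $k,l\geq0$. On $B\times\P^1$ put
$$L_1=L\boxtimes\cO(-k),\qquad L_2=L\boxtimes\cO(-l).$$
Then $P_\nu$ is the fibrewise blow-up of $\P(L_1\oplus L_2\oplus\cO)$ along the zero section of $L_1\oplus L_2$. Let $h,d\in H^2(P_\nu)$ be dual to the divisor at infinity and the exceptional divisor. So $-h$ is the first Chern class of the tautological line bundle. Let $\mathsf p$ be the positive generator of $H^2(\P^1)$. We omit pull-backs from the notation.

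\begin{lemma}\label{classes}
In $H^2(P_\nu;\R)$ we have $u=Nh-d+(\eps-1)[\omega_B]$, and
$$\boxed{u-c_1^v=(k+l)\,\mathsf p+(N-3)\,h+(1+\eps)[\omega_B]-c_1(TB).}$$
\end{lemma}
\begin{proof}
A class in $H^2(P_\nu;\R)$ is determined by its restrictions to a fibre $F$ and to a section of $P_\nu\to B\times\P^1$. On $F$ we have $u=Nh-d$ and $c_1^v=3h-d$.

Use the section given by the vertex $(1,0)$ of $\Delta$, which is the line $L_1$ in the exceptional divisor. Its normal bundle is $L_1\oplus(L_2\otimes L_1^{-1})$, and $R=\eps$ on it. So on this section
$$h=0,\quad d=-[\omega_B]-k\mathsf p,\quad u=\eps[\omega_B]+k\mathsf p,\quad c_1^v=c_1(TB)-[\omega_B]-l\mathsf p .$$
This gives the formula for $u$, and $c_1^v=3h-d+c_1(TB)-2[\omega_B]-(k+l)\mathsf p$.
\end{proof}

The same computation shows that the periods of $\Omega$, and the exponents in $S_{(1,0)}$ and $S_{(0,1)}$, lie in $\frac1N\Z$.

\section{Calculation of the Seidel elements}\label{calculation}

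Assume $(\star)$, and let $E_b\subset P$ be the exceptional curve in the fibre over $b$.

\begin{proposition}\label{leading}
For $\nu=(k,l)\neq(0,0)$ with $k,l\geq0$,
$$\boxed{T^{1-k-l}\,\langle S_\nu,E_b\rangle\ \in\ (-1)^{k+l-1}+\Lambda_+.}$$
\end{proposition}

For a section class $\sigma$ of $P_\nu$, let $\beta\in H_2(B;\Z)$ be its projection. We treat the terms with $\beta=0$ and $\beta\neq0$ separately. Each count is independent of the almost complex structure, so we may use different ones in the two cases. We only use structures for which $P_\nu\to B\times\P^1$ is holomorphic, with $J_B$ on $B$, and which are tame on the fibres. These become tame after adding a large multiple of a symplectic form on $B\times\P^1$, which does not change the counts.

\subsection{The terms with $\beta=0$}
\begin{lemma}\label{vertical}
The terms with $\beta=0$ contribute an element of $(-1)^{k+l-1}+\Lambda_+$ to $T^{1-k-l}\langle S_\nu,E_b\rangle$.
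\end{lemma}
\begin{proof}
A stable map with $\beta=0$ which meets $E_b$ has constant projection to $B$. So it lies in the fibre of $P_\nu\to B$ over $b$, which is the Seidel fibration $F_\nu$ of $F$. Since $\dim_\R F=4$, for a generic structure on $F_\nu$ and a generic representative of $E$ in $F$, the stable maps that contribute are regular sections \cite{Seidel}. They remain regular in $P_\nu$. Indeed the normal bundle of $F_\nu$ is trivial, and its constant sections are cut out by the constraint at $b$. So these terms add up to $\langle S^F_\nu,E\rangle$, where $S^F_\nu$ is the Seidel element of $F$.

The surface $F$ is toric Fano, so the Seidel elements of its facets are the toric divisors \cite{MT}. Thus $S^F_{(1,0)}=S^F_{(0,1)}=\xi$, where $\xi=h-d$, and $S^F_\nu=\xi^{*(k+l)}$. The standard relations in $QH^*(F)$ are
$$\xi*\xi=Td,\qquad \xi*d=\mathrm{pt}-Td,\qquad d*h=T^{N-1}.$$
Put $X=T^{-1}\xi$ and $s_j=T\langle X^{*j},E\rangle$. Since $\langle\xi,E\rangle=1$ and $\langle d,E\rangle=-1$, the first two relations give
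$$s_0=0,\quad s_1=1,\quad s_2=-1,\quad s_3=1 .$$
The first and third give $X^{*4}+X^{*3}=T^{N-3}$, so $s_{j+4}=-s_{j+3}+T^{N-3}s_j$. As $N>3$, induction gives $s_j\in(-1)^{j-1}+\Lambda_+$ for $j\geq1$. The contribution in question is $s_{k+l}$.
\end{proof}

\subsection{The terms with $\beta\neq0$}
\begin{lemma}\label{horizontal}
If $\beta\neq0$ and $\langle a_\sigma,E_b\rangle\neq0$, then $u(\sigma)\geq k+l-1+\eps$.
\end{lemma}
\begin{proof}
Use the almost complex structure on $P_\nu$ induced by $J_B$, by Hermitian connections on $L_1$ and $L_2$, and by the complex structure of $F$. There is a stable map in class $\sigma$ meeting $E_b$.

Let $\bar v:\P^1\to B\times\P^1$ be the projection of one of its components. The connections make $\bar v^*L_1$ and $\bar v^*L_2$ holomorphic. Both have degree $\leq0$, because $L$ is negative and $k,l\geq0$. The component defines a holomorphic line subbundle of $\bar v^*L_1\oplus\bar v^*L_2\oplus\cO$, and this must have degree $\leq0$. So $h\geq0$ on each component, and $h(\sigma)\geq0$.

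The projection of the stable map to $B$ is a non-constant connected genus zero $J_B$-holomorphic curve through $b$. So $\omega_B(\beta)\geq1$, and $(\star)$ gives $c_1(TB)(\beta)\leq\omega_B(\beta)$. Finally, $a_\sigma$ has degree $2$, so $c_1^v(\sigma)=-1$. By Lemma \ref{classes},
$$u(\sigma)=-1+(k+l)+(N-3)h(\sigma)+\eps\,\omega_B(\beta)+\big(\omega_B-c_1(TB)\big)(\beta)\geq k+l-1+\eps.\qedhere$$
\end{proof}

Lemmas \ref{vertical} and \ref{horizontal} prove Proposition \ref{leading}. This is the only use of $(\star)$.

\section{The special fibre is superheavy}\label{special}

\subsection{Linear algebra}
The algebra $QH^{\mathrm{even}}(P)$ is commutative and finite dimensional over the algebraically closed field $\Lambda$. So it is a product of local algebras. Put
$$X_1=T^{-1}S_{(1,0)},\qquad X_2=T^{-1}S_{(0,1)}.$$
These are invertible, and each has a single eigenvalue on each local factor.

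\begin{lemma}\label{eigen}
On some local factor, the eigenvalues of $X_1$ and $X_2$ both have valuation $0$.
\end{lemma}
\begin{proof}
Suppose not. For each local factor choose $i$ such that the eigenvalue $\lambda$ of $X_i$ has $\val\lambda\neq0$. Take the polynomial $t_i-\lambda$ if $\val\lambda>0$, and $1-\lambda^{-1}t_i$ if $\val\lambda<0$. It has coefficients in $\Lambda_0$, and it reduces to $t_i$ or to $1$ modulo $\Lambda_+$. Let $Q(t_1,t_2)$ be $t_1$ times a high power of the product of these polynomials. Then $Q(X_1,X_2)=0$, while $Q$ has no constant term and reduces to a single monomial.

By Proposition \ref{leading}, the functional $a\mapsto T\langle a,E_b\rangle$ sends each non-constant monomial in $X_1,X_2$ into $\pm1+\Lambda_+$. Applying it to $Q(X_1,X_2)$ gives $0\in\pm1+\Lambda_+$, a contradiction.
\end{proof}

Let $e$ be the idempotent of such a factor, and let $\zeta$ be as in \ref{quasi}. The algebra is defined over $\C(\!(T^{1/N})\!)$, whose algebraic closure is the field of Puiseux series. So the exponents of $e$ lie in $\frac1m\Z$ for some $m$, and (S5) applies to $e$.

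\begin{lemma}\label{linear}
For every continuous function $H$ of $\mu$ and every $(k,l)\in\Z^2$,
$$\zeta(H-kx-ly)=\zeta(H)-k-l .$$
\end{lemma}
\begin{proof}
We may assume that $H$ is smooth. Write $X_i*e=\lambda_i(e+n_i)$ with $\val\lambda_i=0$ and $n_i$ nilpotent. For $\nu=(k,l)\in\Z^2$,
$$S_\nu*e=T^{k+l}\lambda_1^k\lambda_2^l\sum_{i,j\geq0}\binom ki\binom lj\,n_1^i*n_2^j*e .$$
The sum involves finitely many fixed classes, with integer coefficients. So $\val(S_\nu*e)\geq k+l-C$, where $C$ is independent of $\nu$. By \eqref{shift}, (S3) and (S1),
$$c(e,H-\langle\nu,\mu\rangle)=c\big((S_\nu*e)*e,H\big)\leq c(e,H)-k-l+C .$$
Apply this to $(jH,j\nu)$, divide by $j$ and let $j\to\infty$. This gives the inequality $\leq$. Applying that inequality to $(H-\langle\nu,\mu\rangle,-\nu)$ gives the reverse one.
\end{proof}

\subsection{Proof of Theorem \ref{heavy}}
Let $K$ be $x+y-2$ or $x-y$. Then $K$ generates a circle action, and $0$ is a regular value, since $K$ is non-zero at the four vertices of $\Delta$. By Lemma \ref{linear}, adding $K$ to a function of $\mu$ does not change $\zeta$.

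Put $F_\pm=\max(\pm K,0)$. Then $F_+=F_-+K$ and $F_++F_-=2F_+-K$. So $\zeta(F_+)$ and $\zeta(F_-)$ have a common value $z\geq0$, and $\zeta(F_++F_-)=2z$. Lemma \ref{max} gives $2z\leq z$. Hence $\zeta(|K|)=0$.

Now let $D=|x+y-2|+|x-y|$. By \eqref{subadd} and smooth approximation, $\zeta(D)=0$. The function $D$ is non-negative and vanishes exactly on $Z$. So for any continuous $H$ and any $\delta>0$ we have $H\leq\max_ZH+\delta+jD$ for large $j$. Thus $\zeta(H)\leq\max_ZH$, and $Z$ is superheavy. \qed

\section{Orderability and translated points}\label{contact}

\subsection{Transporting contact isotopies to $P$}\label{transport}
A contactomorphism $\varphi$ with $\varphi^*\theta=e^f\theta$ lifts to the symplectomorphism $\hat\varphi(R,w)=(Re^{-f(w)},\varphi(w))$ of $S\Sigma$. The lift of a contact isotopy is generated by $R$ times its contact Hamiltonian.

Let $\chi(R)$ be a cut-off function with compact support in $(0,\infty)$. Take $N$ so large that $\supp\chi\subset(2\eps,N-1)$. Let $\gamma(x)$ be a cut-off function supported in $|x-1|<\eps$ and equal to $1$ on an open interval $I\ni1$. For a Hamiltonian $H$ on $S\Sigma$, put
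$$\widetilde H=\gamma(x)\chi(R)H .$$
This has compact support in $W$, so it extends by zero to $P$. Its flow preserves $x$. For $x\in I$ it agrees with $\phi_H^t\times\mathrm{id}$ along trajectories which stay in the interior of $\{\chi=1\}$. In what follows we always choose $\chi$ first, and then $N$.

\subsection{Proof of Theorem \ref{main}(1)}
Suppose there is a contractible positive loop. Choose a smooth family $\varphi_{s,t}\in\Cont(\Sigma)$, for $(s,t)\in[0,1]\times S^1$, such that $\varphi_{0,t}=\varphi_{s,0}=\mathrm{id}$ and $t\mapsto\varphi_{1,t}$ is positive. Let $F_{s,t}$ and $H_{s,t}$ be the homogeneous Hamiltonians generating $\hat\varphi_{s,t}$ in the $s$ and $t$ directions. So $F_{s,0}=0$ and $H_{1,t}>0$. Variation of parameters gives
\begin{equation}\label{variation}
H_{s,t}\circ\hat\varphi_{s,t}=\int_0^s(\partial_tF_{r,t})\circ\hat\varphi_{r,t}\,dr .
\end{equation}

Choose $\chi=1$ on a neighbourhood of the compact set
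$$\bigcup_{s,t}\hat\varphi_{s,t}\,\hat\varphi_{1,t}^{-1}\big(\{1\leq R\leq2\}\big).$$
For each $t$, let $\psi_{s,t}$ be the flow in $s$ of $\widetilde F_{s,t}$ on $P$. Then $\psi_{0,t}=\psi_{s,0}=\mathrm{id}$, so $t\mapsto\psi_{1,t}$ is a contractible loop of Hamiltonian diffeomorphisms. As in \eqref{variation}, it is generated by the function $G_t$ defined by
$$G_t\circ\psi_{1,t}=\int_0^1(\partial_t\widetilde F_{r,t})\circ\psi_{r,t}\,dr .$$
By the choice of $\chi$, the trajectories $r\mapsto\psi_{r,t}\psi_{1,t}^{-1}(z)$ for $z\in Z$ agree with those of the lifted contactomorphisms. Comparing with \eqref{variation}, we get $G_t=H_{1,t}>0$ on $Z$. Also $G$ has mean value zero over $S^1\times P$, because $\psi_{r,t}$ preserves volume and $\widetilde F_{r,t}$ is periodic in $t$.

The Hamiltonian $jG_{jt}$ generates the $j$-th iterate of this loop. So (S4) gives $c(e,jG_{jt})=c(e,0)$. Let $g=\min_tG_t$, a continuous function on $P$. By (S2), $c(e,jg)\leq c(e,0)$ for all $j$, so $\zeta(g)\leq0$. But Theorem \ref{heavy} gives $\zeta(g)\geq\min_Zg>0$. This is a contradiction. \qed

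\subsection{Leafwise intersections}\label{leafwise}
\begin{proposition}\label{leaf}
Assume $(\star)$. Let $g_1,\ldots,g_n$ be compactly supported, Poisson commuting, smooth functions on $S\Sigma$ with $\sum g_i=1$ on $\{1\leq R\leq2\}$. Let $\varphi_1,\ldots,\varphi_n\in\Cont(\Sigma)$. Then there are $i$, $q\in\supp g_i$ and $\tau\in\R$ with
$$\hat\varphi_i(q)=\phi_{g_i}^\tau(q).$$
\end{proposition}
\begin{proof}
Choose contact isotopies from the identity to each $\varphi_i$. Choose $\chi=1$ on a neighbourhood of all trajectories of the lifted isotopies which start in $\bigcup\supp g_i$. Take $N,\gamma,I$ as in \ref{transport}. Let $\gamma_1(x)$ be supported in $I$ with $\gamma_1(1)=1$. The functions $G_i=\gamma_1(x)g_i$ on $P$ Poisson commute, and their sum is $1$ on $Z$. By Theorem \ref{heavy} and \eqref{subadd}, $1\leq\sum\zeta(G_i)$. Fix $i$ with $\zeta(G_i)>0$. Write $G=G_i$, and let $H$ generate the lifted isotopy ending at $\hat\varphi_i$.

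Suppose the conclusion fails for this $i$. The flow of $G$ preserves $\supp G$, and it moves the $S\Sigma$ component of a point along an orbit of $g_i$. On $\supp G$ the map $\phi^1_{\widetilde H}$ equals $\hat\varphi_i\times\mathrm{id}$. So for every $s$, the map $\phi_G^s\phi^1_{\widetilde H}$ has no fixed point in $\supp G$. Its fixed points are therefore fixed points of $\phi^1_{\widetilde H}$ at which $G$ and $dG$ vanish.

By (S4), we may compute $\Spec(sG\#\widetilde H)$ by running the flow of $\widetilde H$ first and that of $sG$ afterwards. The second part of each closed orbit is constant and contributes no action. So $\Spec(sG\#\widetilde H)\subset\Spec(\widetilde H)$. By (S5), the continuous function $s\mapsto c(e,sG\#\widetilde H)$ takes values in a set of measure zero, so it is constant. On the other hand, for $s>0$, (S2) gives
$$c(e,sG\#\widetilde H)\geq c(e,sG)-\max|\widetilde H|\geq s\,\zeta(G)-\max|\widetilde H|,$$
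which tends to infinity. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main}(2)}
Changing the sign of the contact form does not change its translated points. So let $\alpha=f\theta$ with $f>0$, and put $\rho=R/f$. Then $R\theta=\rho\alpha$, and the Hamiltonian flow of $\rho$ is the Reeb flow of $\alpha$ on each level of $\rho$. Apply Proposition \ref{leaf} with $n=1$ and $g_1$ a function of $\rho$. We get a point $q=(\rho,w)$ such that $\hat\varphi(q)$ has the same $\rho$-coordinate as $q$, and $\varphi(w)$ lies on the Reeb orbit of $w$. Since $\hat\varphi$ preserves $\rho\alpha$, the first condition says that $(\varphi^*\alpha)_w=\alpha_w$. So $w$ is a translated point. \qed

\subsection{Proof of Theorem \ref{main}(3)}
Suppose every fibre can be displaced. By compactness, $\Phi(B)$ is covered by finitely many open sets $V_i\subset\R^n$ such that $(\Phi\circ\pi)^{-1}(V_i)$ is displaced by some $\varphi_i\in\Cont(\Sigma)$. Let $f_i$ be a partition of unity on $\Phi(B)$ subordinate to this cover. Let $\chi_0(R)$ be a compactly supported function equal to $1$ on $[1,2]$, and put $g_i=\chi_0(R)\,f_i\circ\Phi\circ\pi$.

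Functions pulled back from $B$ commute with $R$, and their bracket on $S\Sigma$ is $R^{-1}$ times their bracket on $B$. So the $g_i$ Poisson commute. The flow of $g_i$ preserves $\supp g_i$, whereas $\hat\varphi_i$ displaces it. This contradicts Proposition \ref{leaf}. \qed

\begin{thebibliography}{99}
\bibitem{AbM} M. Abreu, L. Macarini, \emph{Remarks on Lagrangian intersections in toric manifolds}, Trans. Amer. Math. Soc. 365 (2013).
\bibitem{AFM} P. Albers, U. Fuchs, W. J. Merry, \emph{Orderability and the Weinstein conjecture}, Compos. Math. 151 (2015).
\bibitem{AK1} P. Albers, J. Kang, \emph{Vanishing of Rabinowitz Floer homology on negative line bundles}, arXiv:1508.02525.
\bibitem{AK2} P. Albers, J. Kang, \emph{Rabinowitz Floer homology of negative line bundles and Floer Gysin sequence}, Adv. Math. (2023).
\bibitem{AM} P. Albers, W. J. Merry, \emph{Orderability, contact non-squeezing, and Rabinowitz Floer homology}, J. Symplectic Geom. 16 (2018).
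\bibitem{BKK} J. Bae, J. Kang, S. Kim, \emph{Rabinowitz Floer homology for prequantization bundles and Floer Gysin sequence}, Math. Ann. (2024).
\bibitem{Borman} M. S. Borman, \emph{Symplectic reduction of quasi-morphisms and quasi-states}, J. Symplectic Geom. 10 (2012).
\bibitem{BZ} M. S. Borman, F. Zapolsky, \emph{Quasimorphisms on contactomorphism groups and contact rigidity}, Geom. Topol. 19 (2015).
\bibitem{Cant} D. Cant, \emph{Contactomorphisms of the sphere without translated points}, preprint (2022).
\bibitem{CKZ} D. Cant, E. Kilgore, J. Zhang, \emph{Equivariant Floer cohomology for contactomorphisms of quotient spaces}, arXiv:2602.21152.
\bibitem{CCD} B. Chantraine, V. Colin, G. Dimitroglou Rizell, \emph{Positive Legendrian isotopies and Floer theory}, Ann. Inst. Fourier 69 (2019).
\bibitem{EKP} Y. Eliashberg, S. S. Kim, L. Polterovich, \emph{Geometry of contact transformations and domains: orderability versus squeezing}, Geom. Topol. 10 (2006).
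\bibitem{EP} Y. Eliashberg, L. Polterovich, \emph{Partially ordered groups and geometry of contact transformations}, Geom. Funct. Anal. 10 (2000).
\bibitem{EnP} M. Entov, L. Polterovich, \emph{Rigid subsets of symplectic manifolds}, Compos. Math. 145 (2009).
\bibitem{FOOO} K. Fukaya, Y.-G. Oh, H. Ohta, K. Ono, \emph{Spectral invariants with bulk, quasi-morphisms and Lagrangian Floer theory}, Mem. Amer. Math. Soc. 260 (2019).
\bibitem{FO} K. Fukaya, K. Ono, \emph{Arnold conjecture and Gromov--Witten invariant}, Topology 38 (1999).
\bibitem{Ginzburg} V. L. Ginzburg, \emph{Coisotropic intersections}, Duke Math. J. 140 (2007).
\bibitem{Givental} A. Givental, \emph{Nonlinear generalization of the Maslov index}, Adv. Soviet Math. 1 (1990).
\bibitem{GKPS} G. Granja, Y. Karshon, M. Pabiniak, S. Sandon, \emph{Givental's non-linear Maslov index on lens spaces}, Int. Math. Res. Not. (2021).
\bibitem{HLS} V. Humili\`ere, F. Le Roux, S. Seyfaddini, \emph{Towards a dynamical interpretation of Hamiltonian spectral invariants on surfaces}, Geom. Topol. 20 (2016).
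\bibitem{KM} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press (1998).
\bibitem{MSV} C. Y. Mak, Y. Sun, U. Varolgunes, \emph{A characterization of heaviness in terms of relative symplectic cohomology}, J. Topol. 17 (2024).
\bibitem{McDuff} D. McDuff, \emph{Quantum homology of fibrations over $S^2$}, Internat. J. Math. 11 (2000).
\bibitem{MT} D. McDuff, S. Tolman, \emph{Topological properties of Hamiltonian circle actions}, Int. Math. Res. Pap. (2006).
\bibitem{Oh} Y.-G. Oh, \emph{Construction of spectral invariants of Hamiltonian paths on closed symplectic manifolds}, Progr. Math. 232, Birkh\"auser (2005).
\bibitem{Ritter} A. F. Ritter, \emph{Floer theory for negative line bundles via Gromov--Witten invariants}, Adv. Math. 262 (2014), arXiv:1106.3975.
\bibitem{Sandon} S. Sandon, \emph{A Morse estimate for translated points of contactomorphisms of spheres and projective spaces}, Geom. Dedicata 165 (2013).
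\bibitem{Seidel} P. Seidel, \emph{$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom. Funct. Anal. 7 (1997).
\bibitem{Smith} I. Smith, \emph{Floer cohomology and pencils of quadrics}, Invent. Math. 189 (2012).
\bibitem{SUV} Y. Sun, I. Uljarevi\'c, U. Varolgunes, \emph{Contact big fiber theorems}, preprint (2025).
\bibitem{Varolgunes} U. Varolgunes, \emph{Mayer--Vietoris property for relative symplectic cohomology}, Geom. Topol. 25 (2021).
\end{thebibliography}

\end{document}
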